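\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\TN}{\mathrm{TN}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Nearly K\"ahler manifolds of cohomogeneity two]{$6$-dimensional nearly K\"ahler manifolds\\ of cohomogeneity two}
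\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $S^2\times S^4$ and $S^2\times S^2\times S^2$ carry infinitely many strict nearly K\"ahler structures of cohomogeneity two. We also show that the compact simply connected strict nearly K\"ahler $6$-manifolds with $b_2=5$ and $b_3=0$ realize infinitely many rational homotopy types.
\end{abstract}
\maketitle

\section{Introduction}

An almost Hermitian manifold $(M,g,J)$ is {\it nearly K\"ahler} (NK) when $\nabla J$ is skew-symmetric, and it is {\it strict} when $\nabla_vJ\neq0$ for all $v\neq 0$. Nagy's decomposition theorem \cite{N} singles out dimension six as a basic case. In this dimension a strict NK metric is Einstein with positive scalar curvature \cite{G}, which we normalize to $30$, and its cone has holonomy contained in $\G_2$ \cite{Ba}.

Very few compact simply connected examples appear in the literature. The homogeneous ones are $S^6$, $S^3\times S^3$, $\bC P^3$ and $\SU_3/\mathrm T^2$ \cite{Bu}. Podest\`a and Spiro \cite{PS1,PS2} began the study of cohomogeneity one. There are finitely many possible actions, and the underlying manifolds are $S^6$, $S^3\times S^3$, $\bC P^3$ and $S^2\times S^4$ (for the last one, see \cite{FH}). Foscolo and Haskins \cite{FH} found one inhomogeneous structure on each of the first two. They conjectured that cohomogeneity one gives nothing else, and in particular nothing on $S^2\times S^4$. Madnick \cite{Ma} developed the local theory in cohomogeneity two and raised the question whether compact simply connected examples exist.

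In this paper we answer that question, and we do so on manifolds that were not known to carry any strict NK structure.

\begin{theo}\label{T1}
Each of $S^2\times S^4$ and $S^2\times S^2\times S^2$ admits infinitely many pairwise non-homothetic strict NK structures whose isometry groups act with cohomogeneity two. They are invariant under almost effective actions of $\SU_2\times\U_1$, and their volumes tend to zero.
\end{theo}

Thus every simply connected $6$-dimensional product of spheres has a strict NK structure. The cones over the new metrics have holonomy exactly $\G_2$, by \cite{Ba}. Our second result shows that the Betti numbers do not determine the topology of a strict NK manifold up to finitely many possibilities, even rationally.

\begin{theo}\label{T2}
The compact simply connected strict NK $6$-manifolds with $b_2=5$ and $b_3=0$ have infinitely many non-isomorphic rational cohomology rings.
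\end{theo}

Both theorems come from one construction. The homogeneous NK manifold $M_0=S^3\times S^3$ has a free circle action generated by a Killing field $X$ of constant length (cf.\ \cite{MNS}). The quotient $B$ is the unit tangent bundle of $S^3$, with its natural $\SO_4$-action. We call a surface $\Sigma\subset B$ {\it special} if the lifts orthogonal to $X$ of its tangent planes are $J$-invariant. Such a surface inherits a metric and an orientation. If it is null-homologous, it determines in \S\ref{MN} a sequence of compact simply connected $6$-manifolds $M_N$. Each has a circle action with orbit space $B$, which fixes a copy of $\Sigma$ and is free elsewhere.

\begin{theo}\label{T3}
Let $\Sigma\subset B$ be a non-empty closed embedded special surface, possibly disconnected, with $[\Sigma]=0$ in $H_2(B;\bZ)$. Assume that $\Sigma$ is invariant under a compact group $\Gamma\subset\SO_4$ and that $12$ is not an eigenvalue of the Laplacian on $\Gamma$-invariant functions on $\Sigma$. Then, for all large $N$, the manifold $M_N$ has a strict NK structure invariant under an extension $\widetilde\Gamma$ of $\Gamma$ by the circle, and $N\vol(M_N)\to\vol(M_0)$.
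\end{theo}

The metric resembles that of $M_0/\bZ_N$ away from $\Sigma$, and a bundle of small Taub--NUT spaces near $\Sigma$. Its cone realizes the picture, familiar in physics, of a $\G_2$-metric as the lift of a D6-brane \cite{AW}. Circle-invariant $\G_2$-metrics were studied in \cite{AS}. Collapsing families with a free action were constructed in \cite{FHN}, where singularities along a special Lagrangian are proposed as a further step. Our model near $\Sigma$ combines the ansatz of \cite{GH} with the method of Joyce and Karigiannis \cite{JK}, who glue Eguchi--Hanson spaces along an associative submanifold; see also \cite{F} for dimension four. The equation that we solve is a version for cones of the one used by Joyce \cite[\S10.3]{J}. The proof gives no explicit lower bound for $N$, and it leaves the conjecture of \cite{FH} untouched.

\medskip
Section 2 collects the facts we need on cones and on $M_0$, and defines $M_N$. In Section 3 we deduce Theorems \ref{T1} and \ref{T2} from Theorem \ref{T3}, which is proved in Section 4.

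\medskip
We write $\Delta=dd^*+d^*d$. Indices $(i,j,k)$ appearing together are a cyclic permutation of $(1,2,3)$. The notation $a\lesssim b$ means $a\le Cb$ with $C$ independent of $N$.

\section{Preliminaries}

\subsection{Cones and $\G_2$-structures}
We refer to \cite{Br} and \cite[Ch.~10]{J} for the following facts. A positive $3$-form $\f$ on a $7$-manifold determines a metric $g_\f$, a $4$-form $\Theta=\Theta(\f)=*\f$ and splittings $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14}$, $\Lambda^4=\Lambda^4_{1+7}\oplus\Lambda^4_{27}$. Here $\Lambda^4_{1+7}$ consists of the forms $f\Theta+\alpha\wedge\f$. The derivative of $\Theta$ has the shape
\begin{equation}\label{DTheta}
\Theta'(\zeta)=-*\zeta+f(\zeta)\Theta+\alpha(\zeta)\wedge\f ,
\end{equation}
with $f(\zeta)$, $\alpha(\zeta)$ algebraic and linear in $\zeta$. A $2$-form satisfies $\beta\wedge\f=-*\beta+3*\beta_7$ and $\beta_{14}\wedge\Theta=0$. If $d\f=0$, then $d\Theta=\tau\wedge\f$ with $\tau\in\Lambda^2_{14}$. If also $\tau=0$, then $\f$ is parallel and $g_\f$ is Ricci-flat.

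Let $M$ be a compact connected $6$-manifold. A tensor $u$ on $\bR\times M$ is {\it homogeneous of weight $w$} if $\cL_{\partial_t}u=wu$. Its norms are always computed along $t=0$. A closed form $u$ of weight $w\ne0$ has the primitive $\iota_{\partial_t}u/w$. A strict NK structure on $M$ is the same as an $\SU_3$-structure with
\begin{equation}\label{NK}
d\omega=3\psi_+,\qquad d\psi_-=-2\omega^2 .
\end{equation}
Equivalently, $\f=e^{3t}(dt\wedge\omega+\psi_+)$ and $\Theta(\f)=e^{4t}(\frac12\omega^2-dt\wedge\psi_-)$ are closed.

Let $*$ be the star of a cone metric $e^{2t}(dt^2+g)$. Consider the general closed forms $\zeta=e^{3t}(dt\wedge a+\frac13da)$ and $\Xi=e^{4t}(4dt\wedge c+dc)$, of degree and weight $3$ and $4$ respectively, and a $4$-form $E=e^{4t}(E_4+dt\wedge E_3)$. The equation $*\zeta+\Xi=E$ is equivalent to the following system on $(M,g)$:
\begin{equation}\label{lin}
(12-d^*d)a=12*E_4-3*dE_3,\qquad 4c=E_3+\tfrac13*da .
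\end{equation}
We put $E^\top=e^{4t}E_4$.

\begin{lem}\label{cone}
Let $\f$ be a parallel $\G_2$-structure of weight $3$ on $\bR\times M$. Then $M$ has a strict NK structure invariant under every compact group of diffeomorphisms of $M$ preserving $\f$. If $g_\f$ is $\delta$-close to $dt^2+g$ along $t=0$, its volume is $(1+O(\delta))\vol(M,g)$.
\end{lem}

\begin{proof}
On functions of weight $0$, $e^{2t}\Delta$ is an elliptic operator on $M$ with no term of order zero. The kernel of its adjoint is therefore spanned by a positive function (cf.\ \cite{Ga}). By Green's formula, this means that there is a positive harmonic function $b^{-5}$ of weight $-5$, unique up to scale. Then $p=|db|^2$ has weight $0$ and $\Delta b^2=-14p$. As in \cite{Co}, Bochner's formula for $b^2$ gives
$$-2b^2\Delta p-10\langle db^2,dp\rangle=|\operatorname{Hess}b^2-2p\,g_\f|^2 .$$
Since $p$ attains its maximum, it is constant, and we scale $b$ so that $p=1$. Now $W=b\nabla b$ satisfies $\nabla W=\mathrm{Id}$, so $d\iota_W\f=3\f$ and $d\iota_W\Theta=4\Theta$. These equations restrict to \eqref{NK} on $\{b=1\}$, which is a graph over $M$. Its volume is $7\vol\{b\le1\}=\int_{t=0}b^{-7}\iota_{\partial_t}\vol_\f$. At the extrema of $b|_{t=0}$ we have $db=b\,dt$, hence $b|_{t=0}=1+O(\delta)$.
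\end{proof}

\subsection{The homogeneous $S^3\times S^3$}
View $M_0=\Spin_4$ as the double cover of the space of oriented orthonormal bases $(e_0,\dots,e_3)$ of $\bR^4$. The forms $u_i=\langle de_0,e_i\rangle$ and $w_i=\langle de_j,e_k\rangle$ satisfy
$$du_i=-u_j\wedge w_k-w_j\wedge u_k,\qquad dw_i=-u_j\wedge u_k-w_j\wedge w_k .$$
It follows that the unitary coframe $z_i=u_i/\sqrt3+\sqrt{-1}\,w_i/3$, with complex volume form $z_1\wedge z_2\wedge z_3$, solves \eqref{NK}. This is the homogeneous NK structure. We denote its metric by $g_0$, its K\"ahler form by $\omega$, and the forms on its cone by $\f_0,\Theta_0$.

Rotation of $(e_1,e_2)$ lifts to a free circle action of period $2\pi$, whose generator $X$ has length $2/3$. The connection form is $\theta_0=w_3/2$ and the quotient is $B=\{(e_0,e_3)\}$. We set $F_0=d\theta_0$; the class of $F_0/2\pi$ generates $H^2(B;\bZ)\cong\bZ$.

\begin{lem}\label{spec0}
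On $M_0$, the operator $d^*d$ on $1$-forms has no eigenvalue in $(0,10)$, and the kernel of $d^*d-12$ on $2$-forms is $\bR\omega$.
\end{lem}

\begin{proof}
Since $\mathrm{Ric}=5$, Bochner's formula gives $\Delta\ge10$ on coclosed $1$-forms, with equality only for Killing fields. On functions, $\Delta$ is three times the Casimir operator of $\mathfrak{so}_4$ plus six times that of $\mathfrak{so}_3$. Its eigenvalues are thus sums of three numbers $\frac32n(n+2)$, $n\in\bZ$, and $14$ is not among them.

Let $\xi$ be a harmonic $1$-form of weight $2$ on the cone (cf.\ \cite{KL} for this kind of argument). The function $d^*\xi$ is harmonic of weight $0$, hence constant. After subtracting a multiple of $d(e^{2t})$ we have $d^*\xi=0$. Write $\xi=d(e^{2t}u)+e^{2t}(f\,dt+\mu)$ with $d^*\mu=0$. The equation $d^*d\xi=0$ gives $d^*d\mu=10\mu-5\,df$. So $\mu$ is Killing and $f$ is a constant, which we absorb in $u$. Finally $d^*\xi=0$ gives $\Delta u=14u$, so $u=0$.

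Now let $d^*da=12a$. By \eqref{lin}, the coclosed form $e^{3t}a$ is harmonic on the cone. So is its $\Lambda^2_7$-component, which corresponds to the $1$-form $e^{2t}(\langle a,\omega\rangle dt+\langle a,\iota_{(\cdot)}\psi_+\rangle)$. Hence $\langle a,\omega\rangle$ is constant, and the part of $a$ of type $(2,0)+(0,2)$ is $\iota_K\psi_+$ with $K$ Killing. As $K$ preserves $\omega$ \cite[Prop.~3.1]{MNS}, the form $\iota_K\psi_+=-\frac13d\iota_K\omega$ is orthogonal to $a$, so $K=0$. Since $d^*d\omega=12\omega$, the form $a$ is a multiple of $\omega$ plus a coclosed primitive $(1,1)$-form of eigenvalue $12$. Moroianu and Semmelmann \cite{MS} proved that on $S^3\times S^3$ every such form vanishes.
\end{proof}

\subsection{The manifolds $M_N$}\label{MN}
Let $\Sigma$ be as in Theorem \ref{T3} and put $L=\bR\times\Sigma\subset\bR\times B$. Identify a neighborhood of $\Sigma$ with a disc bundle by the normal exponential map. The horizontal lift of $TL$ is associative. Hence a local oriented orthonormal coframe $\sigma^1,\sigma^2,\sigma^3$ of $L$, of weight $1$, determines linear normal coordinates $y=(y_1,y_2,y_3)$, of weight $2$, such that at the points over $L$
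\begin{equation}\label{along}
\f_0=\sigma^{123}-\sum\sigma^i\wedge(\theta_0\wedge dy_i+v\,dy_j\wedge dy_k),\qquad v=|X|^{-2}=\tfrac94e^{-2t}.
\end{equation}
Let $r=|y|$, extended to a positive $\Gamma$-invariant function on $B\setminus\Sigma$, and let $\nu=y/r$. Choose a $\Gamma$-invariant metric connection $Dy=dy+A\times y$ on the normal bundle of $\Sigma$, with curvature $F_A$. The form
$$F_\nu=\tfrac12\sum\nu_i\,D\nu_j\wedge D\nu_k-\tfrac12\,\nu\cdot F_A$$
is closed and has integral $2\pi$ on the $2$-spheres linking $\Sigma$.

Since $[\Sigma]=0$, some class in $H^2(B\setminus\Sigma;\bZ)$ takes the value $1$ on all linking spheres. These classes form a torsor under $H^2(B;\bZ)\cong\bZ$, on which the compact group $\Gamma$ acts by translations, hence trivially. We represent one of them by $F_1/2\pi$, where $F_1$ is $\Gamma$-invariant and $F'=F_1-F_\nu$ is smooth across $\Sigma$.

Put $\ep=1/N$ and consider the circle bundle over $B\setminus\Sigma$ with curvature $NF_0+F_1$. Let $\theta$ be $\ep$ times its connection form, and denote again by $X$ the vertical field with $\theta(X)=1$. Let $H:\bC^2\to\bR^3$ be the Hopf map, with $|H(q)|=|q|^2$. Over a disc $U\subset\Sigma$, lift $A$ to $\mathfrak{su}_2$ and set $\vartheta=\operatorname{Im}\langle q,Dq\rangle/|q|^2$. For the appropriate sign of $H$ we have $d\vartheta=F_\nu$. So near $U$ our bundle is an open subset of $U\times(\bC^2\setminus0)$, with
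\begin{equation}\label{chart}
y=\ep e^{2t}H(q),\qquad \theta=\ep\vartheta+s,\qquad ds=F_0+\ep F' .
\end{equation}
Here $s$ is a smooth local $1$-form on $B$, bounded with all its derivatives uniformly in $N$. Two such charts differ by an $\SU_2$-valued function on $\Sigma$ and a $\U_1$-valued function that is smooth on $B$. Adding the sets $U\times\{0\}$ thus gives a smooth compact manifold $M_N$. As $B\setminus\Sigma$ is simply connected, the automorphisms of the connection covering elements of $\Gamma$ form an extension $\widetilde\Gamma$ of $\Gamma$ by the circle, and this group acts on $M_N$.

The Euler class $e$ of the bundle is $1$ on a linking sphere, and $\Sigma$ has codimension four in $M_N$. Therefore
\begin{equation}\label{top}
\pi_1(M_N)=0,\qquad H^2(M_N)=H^2(B\setminus\Sigma)/\bZ e,\qquad \chi(M_N)=\chi(\Sigma).
\end{equation}

\subsection{Special spheres}\label{spheres}
We end with the examples to which Theorem \ref{T3} will be applied. A surface is special exactly when $u_3$ and $z_1\wedge z_2$ vanish on it, that is, when $u_3=0$ and $w_1\wedge w_2=3u_1\wedge u_2$. For instance, the unit normals of a surface of Gauss curvature $4$ in $S^3$ form a special surface.

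Using quaternions, identify $B$ with $S^3\times S^2$ by $(e_0,e_3)\mapsto(e_0,\bar e_0e_3)$. For $p\in S^3$ define
$$S_\pm(p)=\{(p\,e^{sn},n):n\in S^2\},\qquad s=\pm\pi/6 .$$
If $n_i=\langle p\,dn,e_i\rangle$, then on this sphere $(u_1,u_2,u_3)=\sin s\,(n_1,n_2,0)$ and $(w_1,w_2)=\cos s\,(-n_2,n_1)$. We read off the following.
\begin{itemize}
\item[i)] $S_\pm(p)$ is special, with $1/6$ times the unit round metric. Its eigenfunctions of eigenvalue $12$ are the linear functions of $pn\in T_pS^3$.
\item[ii)] $\omega$ restricts to a fixed multiple of $\sin2s\ n_1\wedge n_2$. So $S_+(p)$ and $S_-(p)$ are opposite generators of $H_2(B;\bZ)$.
\item[iii)] Distinct spheres of the same sign are disjoint, and $S_+(p)$ meets $S_-(p')$ only if $p$ and $p'$ are at distance $\pi/3$.
\end{itemize}
Let $P\subset S^3$ be a finite $\Gamma$-invariant set with no two points at distance $\pi/3$. If for each $p\in P$ the stabilizer $\Gamma_p$ fixes no nonzero vector of $T_pS^3$, then Theorem \ref{T3} applies to
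$$\Sigma_P=\bigcup_{p\in P}S_+(p)\cup S_-(p).$$

\section{Proof of Theorems \ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\Gamma=\SO_3$ act on the quaternions by conjugation, and take $\Sigma=\Sigma_P$ with $P=\{1\}$ or $P=\{1,-1\}$. By Theorem \ref{T3} the manifolds $M_N$ are NK for large $N$, with volumes tending to zero. The group $\widetilde\Gamma$ is covered by $\SU_2\times\U_1$ and its principal orbits have dimension four.

The projection $M_N\to B\to S^2$ is $\SU_2$-equivariant. Hence $M_N=\SU_2\times_TQ$, where $T$ is the stabilizer of $i\in S^2$ and $Q$ is the closed oriented $4$-manifold lying over $S^3\times\{i\}$. The orbit space of $T\times\U_1$ on $Q$ is the disc $S^3/T$, with boundary $\{e^{si}\}$. The effective quotient of this torus acts freely over the interior. The fixed points lie at $s=\pm\pi/6$ and, in the second case, also at $s=\pi\pm\pi/6$.

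Over each arc between fixed points, $T$ acts on the circle fibers with a constant weight. Up to a fixed sign, this weight is the value of $e$ on the sphere $\{(e^{sn},n)\}$. Now $T$ rotates a small sphere in $S^3$ around a fixed point with weight $2$. The circle bundle has degree $\pm1$ on that sphere, according to the sign of the corresponding component of $\Sigma$. So the weights on adjacent arcs differ by $\pm2$, and by \S\ref{spheres} the signs alternate along the boundary. The weights are therefore alternately $m$ and $m+2$, where $m=\pm N+\mathrm{const}$.

A closed oriented $4$-manifold with an effective $\mathrm T^2$-action, whose orbit space is a disc and which has no nontrivial finite isotropy, is determined up to equivariant diffeomorphism by the isotropy groups along the boundary \cite{OR}. Thus $Q$ is $S^4\subset\bC\oplus\bC\oplus\bR$ in the first case and $S^2\times S^2$ in the second, with $T$ acting by rotations of weights $m$ and $m+2$. In terms of sphere bundles over $S^2$, the manifold $M_N$ is respectively
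$$S\big(\cO(m)\oplus\cO(m+2)\oplus\bR\big)\quad\text{or}\quad S\big(\cO(m)\oplus\bR\big)\times_{S^2}S\big(\cO(m+2)\oplus\bR\big).$$
A vector bundle of rank at least three over $S^2$ is trivial if its second Stiefel--Whitney class vanishes. So the first manifold is always $S^2\times S^4$, and the second is $S^2\times S^2\times S^2$ when $m$ is even.

Neither manifold has a homogeneous strict NK structure \cite{Bu}. If the isometry group had cohomogeneity one, its identity component would be covered by $\SU_2\times\SU_2$, acting in one of finitely many ways \cite{PS1,FH}. These actions restrict to finitely many actions of $\SU_2\times\U_1$. Since $|m|\to\infty$, the cohomogeneity is exactly two for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Write $\bR^4=\bC\oplus\bC$. Let $P=\{p_1,p_2,p_3\}$ consist of the cube roots of unity in the first summand, and let $D_3\subset\mathrm O_2$ be their symmetry group. The group $\Gamma=(D_3\times\mathrm O_2)\cap\SO_4$ satisfies the conditions of \S\ref{spheres}, so the manifolds $M_N$ associated with $\Sigma_P$ are NK for large $N$. We compute their cubic forms.

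Remove from $S^3$ a point of the second summand and identify the rest with $\bR^3$. Each component $\Sigma_\alpha$, where $\alpha=(j,\pm)$, is the graph of a map $f_\alpha:S^2\to\bR^3$. Let $\gamma_\alpha$ be the pull-back of a generator of $H^2(S^2)$ under the map sending $(q,n)$ to the direction of $q-f_\alpha(n)$, with the sign making it $1$ on the linking sphere of $\Sigma_\alpha$. Let $x\in H^2(B)$ satisfy $x[\Sigma_{j,\pm}]=\pm1$. The classes in $H^2(B\setminus\Sigma)$ are
$$\gamma=ax+\sum c_\alpha\gamma_\alpha\qquad\text{with}\qquad\sum_j(c_{j,+}-c_{j,-})=0,$$
and $e=N'x+\sum\gamma_\alpha$ with $N'=\pm N+\mathrm{const}$. By \eqref{top}, $b_2=5$ and $\chi=12$, so $b_3=0$. The numbers $\gamma_\beta[\Sigma_\alpha]$, $\alpha\ne\beta$, are skew in $\alpha,\beta$. Shrinking the spheres to their centers shows that they vanish for different centers, and that $\gamma_{j,-}[\Sigma_{j,+}]=\ell=\pm1$ is independent of $j$.

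Let $F=d\vartheta'$ represent $e$, where $\vartheta'$ is a connection form of period one. Represent $\gamma$ by a form $G$ such that $G-c_\alpha F$ is smooth across $\Sigma_\alpha$, and let $h$ be a function on $B$ equal to $c_\alpha$ near $\Sigma_\alpha$. Then $G-d(h\vartheta')$ is a smooth representative of $\gamma$ on $M_N$. Up to sign, the fiber integral of its cube is
$$3\,dh\wedge(G-hF)^2=d(3hG^2-3h^2G\wedge F+h^3F^2).$$
On the boundary $S^2\times\Sigma_\alpha$ of a tube we have $\gamma=c_\alpha\gamma_\alpha+g_\alpha o_\alpha$ and $e=\gamma_\alpha+e_\alpha o_\alpha$, where $o_\alpha$ is the orientation class of $\Sigma_\alpha$. Stokes' theorem gives $\gamma^3=\pm\sum(3c_\alpha^2g_\alpha-c_\alpha^3e_\alpha)$.

Over $\bQ$ we may subtract a multiple of $e$ and assume $a=0$. Then $g_{j,\pm}=\pm\ell c_{j,\mp}$ and $e_{j,\pm}=\pm(N'+\ell)$. With $u_j=c_{j,+}-c_{j,-}$ and $s_j=c_{j,+}+c_{j,-}$ we obtain
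$$\pm4\gamma^3=\sum_{j=1}^3\big(3N'u_js_j^2+(N'+4\ell)u_j^3\big),\qquad u_1+u_2+u_3=0 .$$
The singular points of the cubic $\{\gamma^3=0\}\subset\mathbb P^4$ are those where all $u_js_j$ vanish and $N's_j^2+(N'+4\ell)u_j^2$ is independent of $j$. Either $u=0$ and $s_1^2=s_2^2=s_3^2$ or, up to a permutation,
$$u_1=-u_2,\qquad u_3=s_1=s_2=0,\qquad N's_3^2=(N'+4\ell)u_1^2 .$$
These points generate the field $\bQ\big(\sqrt{N'(N'+4\ell)}\big)$, which is therefore an invariant of the ring $H^*(M_N;\bQ)$ (for this kind of invariant, cf.\ \cite{T}). If $|N'|$ is an odd prime, it ramifies in this field. Hence infinitely many fields occur.
\end{proof}

\section{Proof of Theorem \ref{T3}}

By Lemma \ref{cone}, we need a parallel $\G_2$-structure of weight $3$ on $\bR\times M_N$. We first build an approximate solution and invert the linearized equation. We then solve the problem modulo $\Lambda^4_{1+7}$, and finally show that this is enough.

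All tensors below are circle-invariant, and homogeneous if they live on a cone. Unless they depend on a chart, we also take them $\Gamma$-invariant, by averaging. Replacing $\theta_0$ by $\theta$ identifies the tensors on $M_0$ and on $M_N$ over $B\setminus\Sigma$. Under this identification, the exterior derivative of $M_N$ is $d+\ep F_1\wedge\iota_X$.

We denote by $\cA^a$ the space of tensors on $\bR\times M_0$ that are smooth for $r>0$ and are bounded by multiples of $r^a$, together with all their iterated derivatives along smooth vector fields tangent to $\{r=0\}$. Differentiation maps $\cA^a$ to $\cA^{a-1}$, and $F_1\in\cA^{-2}$.

\subsection{The approximate solution}
Near $L$ put $V=v+\frac{\ep}{2r}$ and
\begin{gather*}
\omega_i=\theta\wedge Dy_i+V\,Dy_j\wedge Dy_k,\qquad
\beta_i=-y_i\theta+\tfrac12\big(v+\tfrac\ep r\big)(y\times Dy)_i,\\
\f^m=\sigma^{123}-\sum\sigma^i\wedge\omega_i,\qquad
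\Theta(\f^m)=\tfrac16\sum\omega_i^2-\sum\sigma^{jk}\wedge\omega_i,\\
\eta^m=\tfrac13\iota_{\partial_t}\sigma^{123}+\sum\sigma^i\wedge\beta_i,\qquad
\Upsilon^m=\tfrac16\sum\beta_i\wedge\omega_i-\sum\sigma^{jk}\wedge\beta_i .
\end{gather*}
The last four forms do not depend on the frame. If $v$ and $s$ are set equal to zero in the chart \eqref{chart}, the $\omega_i$ become the flat K\"ahler forms in the variable $e^tq$, written with $D$ in place of $d$, and the $\beta_i$ become their linear primitives. The remaining terms are polynomial in $y$, $Dy$ and $s$. So all these forms are smooth on $\bR\times M_N$, and $\f^m$ is positive. The same holds for the metric
$$g^m=g_\Sigma+V^{-1}\theta^2+V|Dy|^2\qquad(t=0),$$
which is a bundle over $\Sigma$ of Taub--NUT spaces $\TN$ of size $\ep$.

Let $g_N$ be the metric on $M_N$ equal to $g^m$ for $r\le\ep^{1/2}$ and to $g_0$ for $r\ge2\ep^{1/2}$, interpolated by a cut-off function of $r/\ep^{1/2}$. The metrics $\ep^{-2}g_N$ have uniformly bounded geometry, since their pointed limits are $\bR^2\times\TN$ and $\bR^5\times S^1$.

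Cover $B$ by finitely many small charts $(x,y)\in\bR^2\times\bR^3$. Those meeting $\Sigma$ are as in \eqref{chart}, with $x$ a coordinate on $\Sigma$. Over the others we trivialize $M_N$ so that $\theta=\ep\vartheta+s$, with $\vartheta$ the angular form of the circle and $s$ bounded as before. Choose cut-off functions $\chi$ on $B$, supported in these charts, such that the interiors of the sets $\{\chi=1\}$ cover $B$. Let $\cZ$ be the finite set of vector fields $\chi\partial_{x_1}$, $\chi\partial_{x_2}$ on $M_N$. In this subsection and the next two, $u=O(w)$ for a tensor $u$ means that, with respect to $g_N$,
$$\sum_{Z\in\cZ}|\cL_Zu|+\sum_{l\le3}\ep^l|\nabla^lu|\lesssim w .$$
We have $g_N=O(1)$, and a fixed element of $\cA^a$ is $O(r^a)$ on $\{r\ge\ep\}$. We put $\varrho=r+\ep$.

\begin{lem}\label{model}
The forms $d\eta^m-\f^m$ and $d\Upsilon^m-\Theta(\f^m)$ are $O(\varrho)$ for $r\le\ep^{1/2}$. Regarded on $\bR\times M_0$, they are polynomials in $\ep$ in which the coefficient of $\ep^l$ lies in $\cA^{1-l}$. Moreover $\eta^m=\eta^0+\ep\eta^1$ and $\Upsilon^m=\Upsilon^0+\ep\Upsilon^1$, with $\eta^0,\Upsilon^0$ smooth and $\eta^1,\Upsilon^1\in\cA^0$.
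\end{lem}

\begin{proof}
Using $d\theta=F_0+\ep F'+\ep F_\nu$ and $D^2y=F_A\times y$, one finds that $D\beta_i-\omega_i$ is the $i$-th component of
$$\Psi=-y\,(F_0+\ep F')+\tfrac12dv\wedge(y\times Dy)+\tfrac v2\,y\times(F_A\times y)+\tfrac{\ep r}2F_A .$$
Note that $y$ and $r$ are smooth on $M_N$. Now $y,r,\beta_i$ are $O(\varrho)$, while $Dy$, $dr$, $\omega_i$ and the smooth forms on $\bR\times B$ are $O(1)$. Hence $\Psi=O(\varrho)$ and $D\omega_i=(F_A\times\beta-D\Psi)_i=O(1)$. The Leibniz rule gives the first claim. It also gives the second, because
$$\beta_i\in\cA^1+\ep\cA^0,\quad\omega_i\in\cA^0+\ep\cA^{-1},\quad\Psi\in\cA^1+\ep\cA^1,\quad D\omega_i\in\cA^0+\ep\cA^0 .$$
The last claim follows from the definitions and $\sum(y\times Dy)_i\wedge Dy_j\wedge Dy_k=0$.
\end{proof}

Next we compute the effect of $\Sigma$ on $M_0$ to first order in $\ep$.

\begin{lem}\label{first}
On $\bR\times M_0$ there are smooth primitives $\eta_0,\Upsilon_0$ of $\f_0,\Theta_0$, forms $\eta_1,\Upsilon_1\in\cA^0$ of the same degrees and weights, and a constant $k_1$ such that:
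\begin{itemize}
\item[a)] near $L$, the forms $\eta_0-\eta^0$ and $\Upsilon_0-\Upsilon^0$ lie in $\cA^2$;
\item[b)] near $L$, the forms $\eta_1-\eta^1-\eta_b$ and $\Upsilon_1-\Upsilon^1-\Upsilon_b$ lie in $\cA^{1/2}$, for some smooth forms $\eta_b,\Upsilon_b$ on $\bR\times B$;
\item[c)] $\f_1=d\eta_1+F_1\wedge\iota_X\eta_0$ and $\Xi_1=d\Upsilon_1+F_1\wedge\iota_X\Upsilon_0$ lie in $\cA^{-1}$, and $\Xi_1+k_1\Theta_0^\top-\Theta'(\f_1)\in\Lambda^4_{1+7}$ with respect to $\f_0$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{along} and Lemma \ref{model}, the closed forms $\f_0-d\eta^0$ and $\Theta_0-d\Upsilon^0$ vanish on $\{r=0\}$. The radial homotopy gives primitives vanishing there to second order. This produces local primitives satisfying a). They differ from global ones by exact forms, which can be cut off.

Extend $\eta^1,\Upsilon^1$ by a fixed cut-off function and consider
$$E=\Theta'(d\eta^1+F_1\wedge\iota_X\eta_0)-(d\Upsilon^1+F_1\wedge\iota_X\Upsilon_0).$$
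By a) and Lemma \ref{model}, the two forms in parentheses agree modulo $\cA^0$ with the $\ep$-derivatives of $\f^m$ and $\Theta(\f^m)$ at $\ep=0$, which lie in $\cA^{-1}$. Since $\f^m|_{\ep=0}-\f_0\in\cA^1$, the singular terms cancel and $E\in\cA^0$.

By \eqref{lin} and Lemma \ref{spec0} we can solve $*\zeta+\Xi+k_1\Theta_0^\top=E$, choosing $k_1$ to make the right-hand side of \eqref{lin} orthogonal to $\omega$. The closed forms $\zeta,\Xi$ depend on $E$ through pseudodifferential operators of order $0$ on $M_0$. If $G$ is the Green operator of $M_0$, a form $d(e^{wt}a)$ has the primitive $e^{wt}(a-dd^*Ga-w\,dt\wedge d^*Ga)$, which is of order $-1$ in $(a,da)$. So $\zeta=d\eta'$ and $\Xi=d\Upsilon'$, where $E\mapsto(\eta',\Upsilon')$ has order $-1$. By \eqref{DTheta}, the forms $\eta_1=\eta^1+\eta'$ and $\Upsilon_1=\Upsilon^1+\Upsilon'$ satisfy the equation in c).

Commutators with vector fields do not raise the order. Hence $\eta',\Upsilon'$ and all their derivatives along fields tangent to $\{r=0\}$ lie in $W^{1,p}$ for every finite $p$, and so in $C^{0,1/2}$. Their restrictions to $\{r=0\}$ are therefore smooth, and each of them is a smooth form plus an element of $\cA^{1/2}$. This completes c). To get b), it suffices to make $\iota_X\eta'$ and $\iota_X\Upsilon'$ vanish at the points of $L$. Without affecting c), we may add to $(\eta',\Upsilon')$ smooth exact forms, or a pair $(\iota_W\f_0,\iota_W\Theta_0)$ with $W$ a smooth vector field of weight $0$.

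Let $n_1,n_2$ be the pull-backs of $\iota_X\eta'$, $\iota_X\Upsilon'$ to $L$. By \eqref{along}, a field $W$ normal to $L$ changes them by $\xi$ and $*_L\xi$, where $\xi=\sum dy_i(W)\sigma^i$ is an arbitrary $1$-form of weight $3$. Take $\xi=du-n_1$, with $u=e^{3t}u_0$ solving
$$d*_Ldu=d(*_Ln_1-n_2).$$
The left-hand side is $e^{4t}(12u_0-\Delta u_0)\,dt\wedge\vol_\Sigma$, so a $\Gamma$-invariant solution exists by hypothesis. The new pull-backs are closed of nonzero weight, hence exact. Extend their primitives to $\bR\times B$, choosing the normal derivatives so that the differentials of the extensions $m_1,m_2$ equal $\iota_X\eta'$, $\iota_X\Upsilon'$ at the points of $L$. Adding $d(\theta_0\wedge m_1)$ and $d(\theta_0\wedge m_2)$ finishes the proof.
\end{proof}

Let $R=\ep^{2/3}$, and let $\chi_R$ be a cut-off function of $r/R$, equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$. On $\bR\times M_N$ define
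\begin{align*}
\f_N&=d\big(\chi_R(\eta^m+\ep\eta_b)+(1-\chi_R)(\eta_0+\ep\eta_1)\big),\\
\Xi_N&=d\big(\chi_R(\Upsilon^m+\ep\Upsilon_b)+(1-\chi_R)(\Upsilon_0+\ep\Upsilon_1)\big).
\end{align*}
We denote by $\|\cdot\|$ the $L^2$ norm of $g_N$, with the measure divided by the period $2\pi\ep$ of $X$. The same normalization is used on $\TN$, and on $M_0$ we divide by $2\pi$. Our main norm is
$$\nn u=\ep^{-8/5}\Big(\|u\|+\sum_{Z\in\cZ}\|\cL_Zu\|\Big)+\|u\|_{C^{2,1/2}_\ep}.$$
In the H\"older norm, the size of $u$ is measured with $g_N$, while derivatives and distances are measured with $\ep^{-2}g_N$. Clearly $\nn{u\otimes u'}\lesssim\nn u\,\nn{u'}$, and $\nn{u\otimes u'}\lesssim\delta\nn u$ if $u'=O(\delta)$ with $\delta$ constant.

\begin{lem}\label{approx}
For large $N$, the form $\f_N$ is positive and its metric differs from $e^{2t}(dt^2+g_N)$ by $O(\ep^{1/3})$. Both $\f_N$ and $\Xi_N$ are $O(1)$, and
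$$\Xi_N+\ep k_1\Xi_N^\top=(1+f_N)\Theta(\f_N)+\alpha_N\wedge\f_N+E_N,$$
where $f_N,\alpha_N$ are $O(\ep^{1/3})$ and $\nn{E_N}\lesssim\ep^{1/15}$.
\end{lem}

\begin{proof}
We take $E_N$ to be the $\Lambda^4_{27}$-component of the left-hand side. By Lemma \ref{first}, the primitives being interpolated differ by an element of $\cA^2+\ep\cA^{1/2}$. Since $\ep R^{-1/2}=R$, Lemma \ref{model} shows that for $r\le2R$
$$\f_N=\f^m+O(R),\qquad\Xi_N=\Theta(\f^m)+O(R).$$
So $f_N,\alpha_N,E_N$ are $O(R)$ there. For $r\ge2R$ we have
$$\f_N=\f_0+\ep\f_1+O(\ep^2r^{-2}),\qquad\Xi_N=\Theta_0+\ep\Xi_1+O(\ep^2r^{-2}).$$
By Taylor's formula and Lemma \ref{first} c), in this region $f_N,\alpha_N$ are $O(\ep/r)$ and $E_N=O(\ep^2r^{-2})$. The $L^2$ norms of $E_N$ and $\cL_ZE_N$ are thus $\lesssim R^{5/2}+\ep^2R^{-1/2}=2\ep^{5/3}$, and its H\"older norm is $\lesssim\ep^{2/3}$. Finally, the metric of $\f^m$ differs from the cone over $g^m$ by $O(\varrho)$, and $g^m-g_0=O(r+\ep/r)$ for $r\ge\ep$.
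\end{proof}

\subsection{The linear problem}
Let $\cD=d+d^*$. The space $\TN$ carries the closed anti-self-dual form $\kappa=c_\ep\,d(\ep\vartheta/V)$. We normalize it by $\|\kappa\|=1$, so that $c_\ep$ is a fixed multiple of $\ep^{-1/2}$ and $|\kappa|\lesssim\ep^{1/2}\varrho^{-2}$.

\begin{lem}\label{hardy}
There is a linear functional $\ell$, with $|\ell(u)|\lesssim\|u\|$, such that every compactly supported circle-invariant form on $\TN$ satisfies
$$\|\varrho^{-1}(u-\ell(u)\kappa)\|\lesssim\|\cD u\| .$$
\end{lem}

\begin{proof}
By scaling we may take $\ep=1$. The Dirichlet energy of an invariant function is its Euclidean energy on $\bR^3$. So the inequalities of Hardy and Kato give $\|\varrho^{-1}u\|\lesssim\|\nabla u\|$. Let $\mathcal H$ be the completion for the norm $\|\nabla u\|$. The curvature decays like $\varrho^{-3}$, so by the Weitzenb\"ock formula $\|\cD u\|^2-\|\nabla u\|^2$ is a compact quadratic form on $\mathcal H$. Hence $\cD:\mathcal H\to L^2$ has closed range. It suffices to show that its kernel is $\bR\kappa$, for we can then take $\ell(u)=\langle u,\kappa'\rangle$ with $\kappa'$ compactly supported and $\ell(\kappa)=1$.

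As $\TN$ is hyperk\"ahler, the curvature term vanishes except on anti-self-dual $2$-forms. An element of the kernel is therefore a closed anti-self-dual form. It can be written as $u=\vartheta\wedge df-V*_{\bR^3}df$, with $f$ smooth on $\TN$, and $du=0$ says that $Vf$ is harmonic on $\bR^3\setminus0$. So $Vf$ is a multiple of $1/r$ plus an entire harmonic function. Since $\varrho^{-1}u\in L^2$, the latter has no spherical harmonics of positive degree. Thus $f$ is a combination of $1$ and $1/V$, and $u\in\bR\kappa$.
\end{proof}

On $M_N$ we set $\kappa_N=c_\ep\chi\,(d(\theta/V)-F_0/v)$, where $\chi$ is a fixed cut-off function equal to $1$ near $\Sigma$. Then $\|d\kappa_N\|\to0$. We also write $\|u\|_1=\|u\|+\|du\|+\|d^*u\|$.

\begin{lem}\label{compact}
\ {\rm a)} Every circle-invariant form on $M_N$ satisfies $\|\cL_Zu\|\lesssim\|u\|_1$ for $Z\in\cZ$.

{\rm b)} Let $u_N$ be circle-invariant $p$-forms with $\|u_N\|_1$ bounded. Along a subsequence, there are an $L^2$ form $u$ of degree $p$ on $M_0$ and an $L^2$ form $f$ of degree $p-2$ on $\Sigma$ (zero if $p<2$) such that $u_N\to u$ in $L^2$ over compact subsets of $B\setminus\Sigma$ and
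$$\lim_{\delta\to0}\limsup_{N\to\infty}\|u_N-\kappa_N\wedge f\|_{L^2(r<\delta)}=0 .$$
In particular $\|u_N\|^2\to\|u\|^2+\|f\|^2$. We then write $u_N\to(u,f)$.
\end{lem}

\begin{proof}
By a partition of unity on $B$, we may assume that the forms are supported over one chart. Away from $\Sigma$, the claims follow from G\aa rding's inequality and Rellich's theorem on $M_0$.

Near $\Sigma$, replacing $\theta$ by $\ep\vartheta$ identifies our forms with forms on the Riemannian product $\Sigma\times\TN$. This changes $d$ and $\cL_Z$ by uniformly bounded algebraic terms, and it takes $\kappa_N$ to $\kappa$ up to an error tending to zero in $L^2$. It takes $g_N$ to a metric that differs from the product by a tensor of size $\lesssim\varrho$ with bounded covariant derivative. Indeed, $A$ enters through the rotational Killing fields of $\TN$, which satisfy these bounds. So does $g^m-g_0$ for $r\ge\ep^{1/2}$, where its size is $\lesssim r+\ep/r$ and its derivative is $\lesssim1+\ep/r^2$.

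The operators $\cD$ of $M_N$ and of the product thus differ by a term bounded by a multiple of $\varrho|\nabla u|+|u|$. On the product, the Weitzenb\"ock formula for $\varrho u$ gives $\|\varrho\nabla u\|\lesssim\|\varrho\cD u\|+\|u\|$, and $\|\cD u\|^2=\|\cD_\Sigma u\|^2+\|\cD_\TN u\|^2$. As the chart is small, we can absorb the difference and obtain
$$\|\nabla_xu\|+\|\cD_\TN u\|\lesssim\|u\|_1 .$$
This proves a). Applying Lemma \ref{hardy} on each fiber, we write $u_N=\kappa\wedge f_N+u_N^\perp$, with $f_N$ bounded in $W^{1,2}(\Sigma)$ and $\|\varrho^{-1}u_N^\perp\|$ bounded. Rellich's theorem, on $\Sigma$ and over compact subsets of $B\setminus\Sigma$, gives b).
\end{proof}

\begin{lem}\label{gap}
There is $c>0$ such that, for large $N$, the operator $d^*d$ on $\widetilde\Gamma$-invariant forms on $(M_N,g_N)$ has the following properties.
\begin{itemize}
\item[a)] It has no eigenvalue in $(0,c]$ on functions, and none in $[3,5]$ on $1$-forms.
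\item[b)] Its eigenforms of degree $2$ with eigenvalue in $[12-c,12+c]$ span a space of dimension at most one. A unit generator $a_N$ satisfies $|\langle a_N,*\Xi_N^\top\rangle|\ge c$.
\end{itemize}
\end{lem}

\begin{proof}
Let $u_N$ be unit eigenforms with positive eigenvalues tending to $\lambda$. They are coclosed, so along a subsequence $u_N\to(u,f)$ and $du_N\to(u',f')$. Forms supported away from a submanifold of codimension three are dense in $W^{1,2}$. Testing against them gives $du=u'$ and $d^*u'=\lambda u$ on $M_0$.

In degree $2$, take a $1$-form $\xi$ and a function $h$ on $\Sigma$. Apply Stokes' theorem to $u_N\wedge\kappa_N\wedge\xi$ and to $h\,(*du_N)\wedge\kappa_N$. Since $\|d\kappa_N\|\to0$ and $\kappa$ is anti-self-dual of norm one, in the limit we get
$$\int_\Sigma(f'\wedge\xi+f\,d\xi)=0,\qquad\int_\Sigma(\langle f',dh\rangle-\lambda fh)\vol_\Sigma=0 .$$
Hence $f'=df$ and $\Delta f=\lambda f$. In every degree $\|u\|^2+\|f\|^2=1$, and in degree $0$ the function $u$ has mean zero.

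Now a) follows from Lemma \ref{spec0}. If $c$ is small and $|\lambda-12|\le c$, then $f=0$ by hypothesis, and $u=\pm\omega/\|\omega\|$ by Lemma \ref{spec0}. Two orthogonal sequences cannot have such limits. Finally, $*\Xi_N^\top$ is bounded and tends to $\omega$ away from $\Sigma$, which proves b).
\end{proof}

From now on, the star of a form on $\bR\times M_N$ refers to $e^{2t}(dt^2+g_N)$, unless it carries a subscript.

\begin{lem}\label{inverse}
For large $N$ there is a linear map assigning to each smooth $\widetilde\Gamma$-invariant $4$-form $E$ of weight $4$ a number $k$ and closed $\widetilde\Gamma$-invariant forms $\zeta,\Xi$, of weights $3$ and $4$, such that
$$*\zeta+\Xi+k\,\Xi_N^\top=E,\qquad\nn\zeta+\nn\Xi+\ep^{-8/5}|k|\lesssim\nn E .$$
\end{lem}

\begin{proof}
We solve \eqref{lin} for $E'=E-k\,\Xi_N^\top$. If the form $a_N$ of Lemma \ref{gap} exists, we choose $k$ to make the right-hand side orthogonal to it, and take $a\perp a_N$. Otherwise we put $k=0$. The pairing of the right-hand side with a $2$-form $u$ is $\lesssim\|E'\|(\|u\|+\|du\|)$. So Lemma \ref{gap} and the spectral theorem give
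$$|k|+\|a\|+\|da\|\lesssim\|E\| .$$
In particular $\|\zeta\|\lesssim\|E\|$ and $\nn{E'}\lesssim\nn E$.

For $Z\in\cZ$, the forms $\cL_Z\zeta$ and $\cL_Z\Xi$ are closed. Hence $a'=\cL_Za$ solves \eqref{lin} for $E''=\cL_ZE'-[\cL_Z,*]\zeta$, and $\|E''\|\lesssim\|\cL_ZE\|+\|E\|$. By \eqref{lin}, the projection of $a'$ to the closed forms equals that of $*E''_4$. Its coexact part depends only on the coexact part of $a$, so it has norm $\lesssim\|a\|+\|da\|$ by Lemma \ref{compact} a). Pairing \eqref{lin} with $a'$ now bounds $\|da'\|$, and we obtain $\|\cL_Z\zeta\|\lesssim\|\cL_ZE\|+\|E\|$.

A ball $\mathcal B$ of radius $2\ep$ has normalized volume comparable to $\ep^5$. It lies over a chart in which $\partial_{x_1},\partial_{x_2}$ agree with elements of $\cZ$ on a neighborhood of fixed size, and its $x$-projection has area $\lesssim\ep^2$. For fixed $y$, apply H\"older's inequality and the embedding $W^{1,2}(\bR^2)\subset L^{20}(\bR^2)$ to $|\zeta|$, and then integrate in $y$. This gives
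$$\int_{\mathcal B}|\zeta|^2\lesssim\ep^{9/5}\Big(\|\zeta\|+\sum\|\cL_Z\zeta\|\Big)^2\lesssim\ep^5\nn E^2 .$$
Thus the mean square of $\zeta$ on $\mathcal B$ is $\lesssim\nn E^2$. The interior Schauder estimates at scale $\ep$ for the elliptic system $d\zeta=0$, $d*\zeta=dE'$ then bound the H\"older norm of $\zeta$. Finally, $\Xi=E'-*\zeta$.
\end{proof}

\subsection{The nonlinear problem}
We look for a triple $x=(\zeta,\Xi,k)$ as in Lemma \ref{inverse} such that $\f=\f_N+\zeta$, $\widehat\Xi=\Xi_N+\Xi$ and $\hat k=\ep k_1+k$ satisfy
\begin{equation}\label{main}
\widehat\Xi+\hat k\,\widehat\Xi^\top=\big(1+f_N-f(\zeta)\big)\Theta(\f)+\big(\alpha_N-\alpha(\zeta)\big)\wedge\f .
\end{equation}
Here $f(\zeta)$ and $\alpha(\zeta)$ are given by \eqref{DTheta} at $\f_N$. By Lemma \ref{approx}, this equation reads
$$*\zeta+\Xi+k\,\Xi_N^\top=-E_N+Q(x).$$
The map $Q$ is algebraic. It consists of the term $-\hat k\,\Xi^\top$, terms linear in $\zeta$ with coefficients $O(\ep^{1/3})$, and terms at least quadratic in $\zeta$. Writing $\nn x=\nn\zeta+\nn\Xi+\ep^{-8/5}|k|$, we have $Q(0)=0$ and, for small $x,x'$,
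$$\nn{Q(x)-Q(x')}\lesssim\big(\ep^{1/3}+\nn x+\nn{x'}\big)\nn{x-x'} .$$
By Lemmas \ref{approx} and \ref{inverse}, the contraction principle in the completion of the space of smooth triples gives a $\widetilde\Gamma$-invariant solution with $\nn x\lesssim\ep^{1/15}$. Equation \eqref{main} expresses $\widehat\Xi$ as a smooth pointwise function of $\zeta$ whose derivative is close to $-*$. So $d\zeta=0$, $d\widehat\Xi=0$ is an overdetermined elliptic system for the $C^{2,1/2}$ form $\zeta$, which is therefore smooth.

\begin{lem}
For large $N$, the closed $\G_2$-structure $\f$ is parallel.
\end{lem}

\begin{proof}
Define $m$ by $(4+m)(1+\hat k)=4$. If $\widehat\Xi=d(e^{4t}c)$, then $e^{mt}$ times the left-hand side of \eqref{main} is $(1+\hat k)\,d(e^{(4+m)t}c)$. Set
$$h_0=1+f_N-f(\zeta),\qquad h=e^{mt}h_0,\qquad\beta=-d\big(e^{mt}(\alpha_N-\alpha(\zeta))\big).$$
Let $\delta\lesssim\ep^{1/15}$ bound $|m|$, $|h_0-1|$ and the $C^0$ distance between $g_\f$ and the cone metric. Writing $d\Theta(\f)=\tau\wedge\f$ and differentiating $e^{mt}$ times \eqref{main}, we get
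$$\beta\wedge\f=h\,\tau\wedge\f+dh\wedge\Theta(\f).$$
Hence $\beta_{14}=h\tau$, while $\beta_7$ corresponds to $dh$ under a $\G_2$-equivariant isomorphism. In particular $\beta\wedge\Theta(\f)=c_0*_\f dh$ for a universal constant $c_0\neq0$. Differentiating once more gives
\begin{equation}\label{sub}
c_0\,d*_\f dh=-h|\tau|^2\vol_\f .
\end{equation}

We first bound $\tau$ by $dh$. Write $\beta=d(e^{(1+m)t}\mu)$, with $\mu$ a $1$-form on $M_N$. The form $-\beta\wedge\f$ is closed of weight $4+m$ and equals $*\beta+E$, where $|E|\lesssim|dh|+\delta|\beta|$. As in \eqref{lin}, this implies
$$d^*d\mu-(1+m)(4+m)\mu=E'+d^*E'',\qquad|E'|+|E''|\lesssim|E| .$$
By Lemma \ref{gap} a), $\|\beta\|\lesssim\|E\|$. Therefore
\begin{equation}\label{one}
\|\tau\|\lesssim\|\beta\|\lesssim\|dh\| .
\end{equation}

Conversely, let $w$ be a function on $M_N$. The $6$-form $e^{-(5+m)t}w*_\f dh$ has weight $0$, so the contraction of its differential with $\partial_t$ integrates to zero on $M_N$. Along $t=0$ we have $dh=dh_0+mh_0\,dt$. So \eqref{sub} gives, for the $L^2$ products of $g_N$,
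$$\big|\langle dw,dh_0\rangle-m(5+m)\langle w,h_0\rangle\big|\lesssim\delta\big(\|w\|+\|dw\|\big)\|dh\|+\sup|w|\,\|\tau\|^2 .$$
With $w=1$ we get $|m|\lesssim\delta\|dh\|+\|\tau\|^2$. Since $|m|\le\delta$ and $|m|\lesssim\|dh\|$, it follows that $m^2\lesssim\delta(\|dh\|^2+\|\tau\|^2)$. Next let $w$ be $h_0$ minus its mean. Then $|w|\le2\delta$, and $\|w\|\lesssim\|dh_0\|$ by Lemma \ref{gap} a). This gives $\|dh_0\|^2\lesssim\delta(\|dh\|^2+\|\tau\|^2)$. Adding the two estimates, we find
$$\|dh\|^2\lesssim\delta\|\tau\|^2 .$$
Together with \eqref{one}, this forces $\tau=0$ for large $N$.
\end{proof}

Lemma \ref{cone} now provides a $\widetilde\Gamma$-invariant strict NK structure on $M_N$. Its volume is asymptotic to $\vol(M_N,g_N)$, hence to $\vol(M_0)/N$. This proves Theorem \ref{T3}. \qed

\end{document}
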